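\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,natbib}
\usepackage[ruled,linesnumbered]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\ty}{\tilde{\mathbf{y}}}
\newcommand{\bbeta}{\boldsymbol\beta}
\newcommand{\btheta}{\boldsymbol\theta}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
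\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\title{Nullmask: Finite-Sample FDR Control at No Asymptotic Cost in Power for Fixed-Design Linear, Count, and Cox Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Outside the Gaussian linear model, variable selection with finite-sample false discovery rate (FDR) control generally relies on knowing the distribution of the covariates. We study whether simulation from the response model can replace this knowledge, and at what price in power. We introduce Nullmask, which replaces a small random fraction of the responses by synthetic null responses, lets an arbitrary algorithm rank the variables, and uses the withheld responses to bound the number of false discoveries along the ranking. Nullmask controls the FDR for every design and sample size. When the number of variables $p$ is a fraction of the sample size, the design is well conditioned, and the response family satisfies two identifiability conditions, the bound is accurate to $o(p)$, up to coefficients of vanishing size. Nullmask then asymptotically retains the discoveries of any stable selection rule whose false discovery proportion is below the target, including rules that know the distribution of the coefficients. The conditions hold for linear, gamma, Poisson and negative binomial regression, and for the censored Cox model with unknown baseline hazard. No such theorem holds for logistic regression: there are orthonormal designs on which Nullmask has power tending to one in all of the former models, while in the logistic model every valid procedure does little better than ignoring the data.
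\end{abstract}

\section{Introduction}

A variable selection method is most useful when it comes with a guarantee on the false discovery rate (FDR; \citealp{BH95}). In the Gaussian linear model with a fixed design, finite-sample guarantees are provided by the knockoff filter \citep{BC15} and by conditional calibration \citep{FL22}. They are not automatic, since the Benjamini--Hochberg procedure can fail for correlated two-sided tests \citep{Dob26}. Both constructions exploit sufficient statistics under the null, as does the general FDR estimator of \citet{LFL24}. This tool is unavailable for most other responses. In Poisson or logistic regression with generic real covariates, the null sufficient statistic determines the whole response vector, and the Cox model offers no useful reduction either.

Existing work on such models follows two routes. The first assumes a distribution for the covariates. Model-X knockoffs \citep{CFJL18} are then valid for any response, and related methods have been developed for Cox and generalized linear models \citep{LYZ23,MKM26}. In the linear model, \citet{ALM22} combined model-X validity with near-optimal power. The second route gives asymptotic guarantees, which rest on sparsity or on a Gaussian design \citep{SC19,DLXL23}.

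Nullstrap \citep{WZL25} proposes a third route: keep the design fixed, rank the variables by any estimator, and choose the threshold by simulating from the response model. Its guarantee, however, presumes a correction factor that exceeds the sup-norm estimation error with high probability. Whether the data-driven factor has this property is left open, and the power guarantee requires every signal to exceed three times the factor. The underlying question thus remains. Can simulation from the response model alone control the FDR, and find the right threshold, when signals are no larger than their standard errors?

We answer this question when $p$ is proportional to $n$ and smaller than $n$. What matters is whether mixtures of the response family are identifiable, in the sense of \citet{Tei61}. If they are, and the nuisance parameter can be identified as well, finite-sample validity is asymptotically free. If the response takes finitely many values, it is not free. Table~\ref{tab:comparison} places the resulting procedure, \textbf{Nullmask}, among existing methods.

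\begin{table}[ht]
\centering\small
\caption{Requirements and guarantees of FDR-controlling methods.}
\label{tab:comparison}
\begin{tabular}{llll}
\toprule
Method & Covariate law & Response model & FDR guarantee\\
\midrule
Fixed-X knockoffs & not needed & Gaussian linear & finite-sample\\
Model-X knockoffs & known & arbitrary & finite-sample\\
Nullstrap & not needed & general & asymptotic, given the correction\\
Nullmask & not needed & general & finite-sample\\
\bottomrule
\end{tabular}
\end{table}

Several ingredients have precedents. Selecting on a randomized response and inferring conditionally on it is the idea of \citet{TT18} and of data fission \citep{LDWR25}. Bounding false discoveries by inverting tests goes back to \citet{GW06} and \citet{GS11}. Counting nulls through Fourier statistics was developed for sequence models by \citet{Jin08} and \citet{Chen19}, and \citet{FSWW26} estimate the distribution of linear regression coefficients by moments. \citet{Hon93} identified baseline hazards from repeated spells of the same subject; we have no such replicates.

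We make three contributions. (1) We construct a finite-sample upper bound on the number of false discoveries along any ranking, and prove that it is asymptotically exact, uniformly over well-conditioned deterministic designs, without sparsity (Theorem~\ref{thm:main}). (2) We verify the assumptions for the standard continuous and count models and for the Cox model. The Cox case rests on a new argument that identifies the baseline hazard although the coefficients cannot be estimated consistently (Theorem~\ref{thm:cox}). (3) We prove that the corresponding conclusions are false for every procedure when the response has finitely many values (Theorem~\ref{thm:binary}).

Section~\ref{sec:method} presents the method and its theory. Section~\ref{sec:glm} treats linear and count models, and Section~\ref{sec:cox} treats the Cox and logistic models. All proofs are in the appendices.

\section{Nullmask}\label{sec:method}

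Table~\ref{tab:notation} collects the main notation.

\begin{table}[ht]
\centering\small
\caption{Notation.}
\label{tab:notation}
\begin{tabular}{ll}
\toprule
$\bX\in\R^{n\times p}$, $\btheta=\bX\bbeta$ & fixed design and linear predictor\\
$F_{\theta,\nu}$, $F_0$ & law of one response; synthetic null law\\
$\ty$, $\xi_i$ & masked responses; indicator that $y_i$ was masked\\
$\cS_k$ & the $k$ highest-ranked variables\\
$V(k)$ & $\#\{j\in\cS_k:\beta_j=0\}$\\
$V_\eta(k)$ & $\#\{j\in\cS_k:|\beta_j|\le\eta\}$\\
$\bA$ & Moore--Penrose inverse of $\bX$\\
$\bR$ & projection orthogonal to $\mathbf 1$ and to the columns of $\bX$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Modeling framework}

The responses take values in a space $\cY$ with a countably generated $\sigma$-field. They are independent, with
\begin{equation}\label{eq:model}
y_i\sim F_{\theta_i,\nu},\qquad \btheta=\bX\bbeta .
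\end{equation}
The nuisance parameter $\nu$ lies in a compact metric space $\cV$, which may be infinite-dimensional. For a given $M>0$, the parameter space is
\[
\Omega=\Big\{(\bbeta,\nu)\in\R^p\times\cV:\ n^{-1}\textstyle\sum_i\theta_i^4\le M\Big\}.
\]
Each $F_{\theta,\nu}$ has a density $f_{\theta,\nu}$ with respect to a known probability law $F_0$, the \emph{synthetic null law}. In the examples, $F_0$ can be any member of the family with $\theta=0$ and full support.

\begin{example}[Linear and gamma models]\label{ex:lin}
Here $y=\theta+\zeta_\nu$. The noise density is continuous in its argument and $\nu$ jointly, its characteristic function has no zeros, and $\Var\zeta_\nu$ is finite and one-to-one in $\nu$. This covers Gaussian noise with unknown variance. After taking logarithms, it also covers log-link gamma regression with unknown shape.
\end{example}

\begin{example}[Count models]\label{ex:count}
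The response is Poisson with mean $e^\theta$, or negative binomial with mean $e^\theta$ and unknown size $\nu$ in a compact subset of $(0,\infty)$.
\end{example}

\begin{example}[Cox model]\label{ex:cox}
The failure time has hazard $\lambda(t)e^\theta$. An independent censoring time has hazard $\lambda_C(t)$, and follow-up ends at time $\tau$. We observe the smallest of the three times, $Y$, and the failure indicator. Both hazards are unknown: $\nu=(\lambda,\lambda_C)$ ranges over a compact set of pairs of nonnegative functions in $C[0,\tau]^2$. We normalize $\Lambda(t)=\int_0^t\lambda$ by $\Lambda(\tau)=1$; an intercept column in $\bX$ absorbs the scale.
\end{example}

The false discovery proportion (FDP) of a selected set $\widehat\cS$ is $\#\{j\in\widehat\cS:\beta_j=0\}/\max(\#\widehat\cS,1)$, and the FDR is its expectation. A procedure is \emph{valid at level $q\in(0,1)$} if its FDR is at most $q$ at every point of $\Omega$.

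\subsection{Nullmask methodology}

\begin{definition}[Masked data]
Fix $\varepsilon\in(0,1)$ and draw independent $\xi_i\sim\mathrm{Bernoulli}(\varepsilon)$. If $\xi_i=0$, put $\tilde y_i=y_i$. If $\xi_i=1$, draw $\tilde y_i$ independently from $F_0$.
\end{definition}

The ranking algorithm receives $(\bX,\ty)$ and is not told which responses were replaced. It is otherwise arbitrary, and any internal randomness is conditioned upon. The density of $\tilde y_i$ is $h_{\theta_i,\nu}$, where $h_{\theta,\nu}=\varepsilon+(1-\varepsilon)f_{\theta,\nu}$. Given $\ty$, the pairs $(\xi_i,y_i)$ are independent, and for bounded $a$,
\begin{equation}\label{eq:cond}
\E[\xi_i\,a(\tilde y_i,y_i)\mid\ty]=\frac{\varepsilon}{h_{\theta_i,\nu}(\tilde y_i)}\int a(\tilde y_i,y)\,F_{\theta_i,\nu}(dy).
\end{equation}
Thus every row retains information about its own $\theta_i$ after the ranking has been fixed. This is why the method works even when fewer than $p$ responses are masked.

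\subsubsection*{Statistics}

Fix a tolerance $\eta\in(0,1)$. Nullmask uses three groups of statistics. Their ingredients are constructed in Appendix~\ref{app:main} and do not depend on $n$ or $\bX$.

The first group identifies the nuisance parameter. For $B,B'$ in a finite list of subsets of $\cY$, it consists of
\begin{equation}\label{eq:nuis}
\frac1n\sum_i\I(y_i\in B),\qquad \frac1n\sum_iR_{ii}\I(y_i\in B),\qquad \frac1n\sum_{i\ne i'}R_{ii'}\I(y_i\in B)\I(y_{i'}\in B').
\end{equation}
The second is the single count $Z=\#\{i:\tilde y_i\in\cY_0\}$, where $\cY_0$ is a set of rare response values.

The third group counts the nulls. Let $\omega$ be a finitely supported random frequency such that $g(b)=\E_\omega e^{\ii\omega b}$ is nonnegative, equals one at zero, and is small on a long range beyond $\eta$. If $\bX$ has full column rank, then
\[
e^{\ii\omega\beta_j}=\prod_ie^{\ii\omega A_{ji}\theta_i}.
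\]
It therefore suffices to estimate each factor nearly without bias from its own row. We cover $\cV$ by finitely many open sets $O_1,\dots,O_L$, and choose bounded real functions $a_{l,d}$ for which \eqref{eq:cond} approximates $\theta_i^d$ when $\nu\in O_l$. We then put
\begin{equation}\label{eq:T}
u_{l,i}(t)=1+\xi_i\sum_{d=1}^D\frac{(\ii t)^d}{d!}a_{l,d}(\tilde y_i,y_i),\qquad
T_l(k)=\operatorname{Re}\sum_{j\in\cS_k}\E_\omega\prod_{i=1}^nu_{l,i}(\omega A_{ji}).
\end{equation}
The index $k$ runs over the grid $\{\lfloor jp/J_0\rfloor:0\le j\le J_0\}$, where $J_0=\lceil4/\eta\rceil$.

\subsubsection*{Threshold selection}

Each candidate parameter is checked against the synthetic data it would generate, and the threshold is chosen to be safe for all candidates that pass. Algorithm~\ref{alg} gives the details. The comparison never requires refitting the ranking algorithm.

\begin{algorithm}[ht]
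\caption{Variable selection via Nullmask}\label{alg}
\textbf{Input:} data $(\by,\bX)$ with $n\ge2$; a ranking algorithm; level $q$; tolerances $\varepsilon,\eta$. Put $\alpha_n=q/\sqrt n$.\\
Mask the responses and rank the variables using $(\bX,\ty)$.\\
Compute the statistics \eqref{eq:nuis}, $Z$ and \eqref{eq:T}. Let $J$ be their total number.\\
Let $\cC$ be the set of $(\bbeta',\nu')\in\Omega$ such that each statistic is within $(J/\alpha_n)^{1/2}$ standard deviations of its mean under $(\bbeta',\nu')$. For \eqref{eq:T}, take both moments conditionally on $\ty$.\\
Put $\overline V(k)=\max_{(\bbeta',\nu')\in\cC}\#\{j\in\cS_k:\beta'_j=0\}$, or $\overline V(k)=k$ if $\cC$ is empty.\\
\textbf{Output:} $\widehat\cS=\cS_{\hat k}$, where $\hat k=\max\{0\le k\le p:\overline V(k)\le(q-\alpha_n)k\}$.
\end{algorithm}

The maximization over $\cC$ can be avoided in large samples. Appendix~\ref{app:main} constructs a fixed finite table that maps the statistics \eqref{eq:nuis} to an index $\hat l$. With $k^-$ the largest grid point not exceeding $k$, define
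\[
\widehat V(k)=T_{\hat l}(k^-)+\eta p/2 .
\]
For fixed tolerances, $\widehat V$ is computed in $O(np^2)$ arithmetic operations.

\subsection{Nullmask theory}

\begin{assumption}[Continuity]\label{as:cont}
For every $y$, the map $(\theta,\nu)\mapsto f_{\theta,\nu}(y)$ is continuous.
\end{assumption}

\begin{assumption}[Identifiable mixtures]\label{as:mix}
For every $\nu$, the only finite signed measure $\mu$ on $\R$ with $\int F_{\theta,\nu}\,\mu(d\theta)=0$ is $\mu=0$.
\end{assumption}

The last assumption says that the means of the statistics \eqref{eq:nuis} determine $\nu$. A \emph{profile} is a triple $(G,H,Q)$ with the following properties. The measure $G$ is a probability law on $\R$ with finite variance, and $H\le G$ is a nonzero measure. The symmetric bilinear form $Q$ on $L^2(G)$ satisfies $0\le Q(f,f)\le\int f^2dG$, and vanishes whenever one argument is an affine function. The motivating example is
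\begin{equation}\label{eq:profile}
G=\frac1n\sum_i\delta_{\theta_i},\qquad H=\frac1n\sum_iR_{ii}\delta_{\theta_i},\qquad Q(f,f')=\frac1nf(\btheta)^\top\bR f'(\btheta),
\end{equation}
where functions act entrywise. Writing $\bar\psi(\theta)=\int\psi\,dF_{\theta,\nu}$ for bounded $\psi$, define
\begin{equation}\label{eq:m}
m_0(\psi)=\int\bar\psi\,dG,\qquad m_1(\psi)=\int\bar\psi\,dH,\qquad m_2(\psi,\psi')=Q(\bar\psi,\bar\psi')-\int\bar\psi\bar\psi'dH .
\end{equation}
For the profile \eqref{eq:profile} and indicator functions, these are the means of \eqref{eq:nuis}.

\begin{assumption}[Identifiable nuisance]\label{as:nuis}
If $\nu$ and $\nu'$, each paired with some profile, give the same $m_0,m_1,m_2$, then $\nu=\nu'$.
\end{assumption}

Fix $\kappa\in(0,1/2)$. Call a design \emph{regular} if
\[
\kappa n\le p\le(1-\kappa)n-1\qquad\text{and}\qquad\bX^\top\bX\succeq\mathbf I_p .
\]
The second condition fixes the units, so that least squares with unit noise has standard errors at most one. No bound is placed on the largest eigenvalue, and the design need not resemble a random matrix.

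\begin{theorem}\label{thm:main}
\emph{(a)} For every design, every ranking algorithm, and every choice of the bounded functions and sets defining the statistics, Algorithm~\ref{alg} is valid at level $q$.

\emph{(b)} Under Assumptions~\ref{as:cont}--\ref{as:nuis}, for all $\varepsilon,\eta\in(0,1)$ there are a choice of statistics and an integer $n_0$, depending only on the response family and $(M,\kappa,q,\varepsilon,\eta)$, with the following property. For every regular design with $n\ge n_0$, every $(\bbeta,\nu)\in\Omega$ and every ranking algorithm, with probability at least $1-\alpha_n$,
\begin{equation}\label{eq:sandwich}
V(k)\le\overline V(k)\le\widehat V(k)\le V_\eta(k)+\eta p\qquad\text{for all }0\le k\le p.
\end{equation}
\end{theorem}

In particular, on regular designs with $n\ge n_0$, the algorithm remains valid with $\widehat V$ in place of $\overline V$, selecting nothing if no $k$ qualifies.

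To express \eqref{eq:sandwich} in terms of power, suppose that the nonzero coefficients do not accumulate at zero:
\begin{equation}\label{eq:noacc}
\lim_{\eta\downarrow0}\ \limsup_{n\to\infty}\ p^{-1}\#\{j:0<|\beta_j|\le\eta\}=0 .
\end{equation}
This allows signals that are any fixed fraction of a standard error. It holds almost surely for independent draws from any fixed distribution. Call a selection rule $\cA$ \emph{stable} along a sequence of problems if $\#\{\cA(\by)\triangle\cA(\ty)\}=o_{\pr}(p)$ whenever $\varepsilon=\varepsilon_n\to0$.

\begin{corollary}\label{cor}
Under Assumptions~\ref{as:cont}--\ref{as:nuis}, there are sequences $\varepsilon_n,\eta_n\to0$ for which Nullmask is valid for every $n$ and satisfies the following, along any sequence of regular designs and of parameters in $\Omega$ obeying \eqref{eq:noacc}. Let $q'<q$.
\begin{enumerate}
\item[(a)] For every ranking algorithm, $\max_k|\overline V(k)-V(k)|=o_{\pr}(p)$.
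\item[(b)] The oracle threshold $k^*=\max\{k:V(k)\le q'k\}$ satisfies $(k^*-\hat k)_+=o_{\pr}(p)$. For each fixed $c>0$, the FDP equals $q+o_{\pr}(1)$ on the event $cp\le\hat k<p$.
\item[(c)] Let $\cA$ be a stable rule whose FDP is at most $q'+o_{\pr}(1)$. If the ranking places $\cA(\ty)$ first, then $\#\{\cA(\by)\setminus\widehat\cS\}=o_{\pr}(p)$.
\end{enumerate}
\end{corollary}

The rule in (c) needs no frequentist guarantee. It may, for instance, be a Bayes rule built from the true distribution of the coefficients. Nullmask makes it valid over all of $\Omega$ and keeps its discoveries.

\section{Nullmask for linear and count models}\label{sec:glm}

\begin{proposition}\label{prop:glm}
The models of Examples~\ref{ex:lin} and~\ref{ex:count} satisfy Assumptions~\ref{as:cont}--\ref{as:nuis}.
\end{proposition}

Theorem~\ref{thm:main} applies to every ranking, and the usual penalized estimators also give stable rules in Corollary~\ref{cor}(c). Consider a canonical generalized linear model with a uniformly strongly convex penalized objective, such as the Gaussian LASSO on a regular design or the Poisson Elastic Net with fixed penalties. The minimizer $\hat\bbeta$ is Lipschitz in $\bX^\top\by$. If $\|\bX\|$ and the average second moments of the real and synthetic responses are bounded, then $\E\|\hat\bbeta(\by)-\hat\bbeta(\ty)\|^2=O(\varepsilon n)$. Thresholding $|\hat\beta_j|$ is then stable, provided that the estimates do not accumulate at the threshold.

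\section{Nullmask for Cox and logistic models}\label{sec:cox}

In the Cox model, the marginal distribution of the survival times cannot separate the baseline hazard from the spread of the $\theta_i$. Nor can we plug in an estimate of $\btheta$, since consistent estimation is in general impossible when $p$ is proportional to $n$. The only information we use is that $\btheta$ lies in a subspace of codimension proportional to $n$. This is enough.

\begin{theorem}\label{thm:cox}
The censored Cox model of Example~\ref{ex:cox} satisfies Assumptions~\ref{as:cont}--\ref{as:nuis}. Hence Theorem~\ref{thm:main} and Corollary~\ref{cor} hold with unknown baseline and censoring hazards.
\end{theorem}

The proof supposes that two time scales both explain the data, and computes the residual variance of the difference of their logarithms. A covariance identity for the extreme value distribution, combined with Young's inequality, shows that this variance cannot be positive.

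A response with finitely many values violates Assumption~\ref{as:mix}, as is classical for binomial mixtures \citep{Tei63}. The next theorem shows that this limits every procedure, including randomized ones.

\begin{theorem}\label{thm:binary}
\emph{(a)} Let $\cY$ be finite, let $\theta\mapsto F_\theta$ be continuous, and let $\bX$ consist of $N\ge2$ stacked copies of $\mathbf I_p$. Draw the $\beta_j$ independently from $\pi_0\delta_0+(1-\pi_0)G_1$, where $0<\pi_0<1$, $G_1(\{0\})=0$, and the support of $G_1$ contains $0$ and lies in $[-M^{1/4},M^{1/4}]$. There is $c>0$, independent of $p$ and $q$, such that every procedure valid at level $q$ has prior-averaged FDR at most $q/(1+c)$.

\emph{(b)} Consider logistic regression and integers $2\le d<N$. There are $\gamma>0$ and, for every $b\ge1$, a design with orthonormal columns and $(n,p)=(Nb,db)$, such that the following holds. Every procedure valid at level $q$ satisfies
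\[
\E[\#\widehat\cS]/p\le q+1/d
\]
at some $\bbeta\in\Omega$ with $\min_j|\beta_j|\ge\gamma$.
\end{theorem}

Part (a) says that valid procedures cannot spend their whole error budget, in contrast with Corollary~\ref{cor}(b). Part (b) describes a complete loss of power, since selecting everything with probability $q$ is valid and has power $q$. On the same designs and coefficients, Nullmask selects all $p$ variables with probability tending to one in Examples~\ref{ex:lin}--\ref{ex:cox}. The ratio $p/n=d/N$ can be any rational number in $(0,1)$, and $d$ can be arbitrarily large.

\section{Discussion}

In the proportional regime, simulation from the response model can replace knowledge of the covariate distribution. For linear, gamma, count and Cox models, it gives finite-sample FDR control and asymptotically recovers the threshold of an oracle that knows which variables are null. For binary responses, no method achieves this on all regular designs.

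The results have several limits. First, the power guarantee requires $p<n$, and its error is $o(p)$. It says nothing when the discoveries form a vanishing fraction of the variables. Second, $n_0$ is obtained by compactness and may be very large. We have not studied numerical performance, and practical choices of the functions $a_{l,d}$ remain to be developed. Third, the ranking sees slightly masked data, so the comparison with rules run on the original data requires stability. Finally, Theorem~\ref{thm:binary} concerns particular designs and finite response spaces. It does not rule out oracle power for logistic regression on generic designs, and we have not proved that Assumption~\ref{as:mix} is necessary for every response family.

\appendix

\section{Lemmas and proof of Theorem~\ref{thm:main}}\label{app:main}

We use the Efron--Stein inequality: a function of independent variables has variance at most $\frac12\sum_i\E|\Delta_i|^2$, where $\Delta_i$ is its change when variable $i$ is redrawn. By Scheff\'e's lemma, Assumption~\ref{as:cont} makes $F_{\theta,\nu}$ continuous in total variation. Hence $\bar\psi(\theta)$ is jointly continuous in $(\theta,\nu)$ for bounded $\psi$.

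Put $w(\theta)=\{1+\log(1+\theta^2)\}^{1/2}$. For $K\ge1$, let $\chi$ be the continuous function that equals $\theta$ on $[-K,K]$, vanishes outside $[-2K,2K]$, and is linear on the two remaining intervals.

\begin{lemma}\label{lem:inverse}
Under Assumptions~\ref{as:cont} and~\ref{as:mix}, fix $\varepsilon,\rho\in(0,1)$, $K\ge1$ and $D\ge1$. There are a set $\cY_0$, a finite open cover $O_1,\dots,O_L$ of $\cV$, and bounded functions $a_{l,d}$ on $\cY^2$ that vanish when their first argument is in $\cY_0$, such that:
\begin{enumerate}
\item[(i)] $F_0(\cY_0)\le K^{-4}$, and $F_{\theta,\nu}(\cY_0)\le K^{-4}$ for $|\theta|\le K$ and $\nu\in\cV$;
\item[(ii)] for $\nu\in O_l$, $\theta\in\R$, $\tilde y\notin\cY_0$ and $1\le d\le D$,
\[
\Big|\frac{\varepsilon}{h_{\theta,\nu}(\tilde y)}\int a_{l,d}(\tilde y,y)\,F_{\theta,\nu}(dy)-\chi(\theta)^d\Big|\le\rho\,w(\theta).
\]
\end{enumerate}
\end{lemma}

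\begin{proof}
For each $y$, the map $(\theta,\nu)\mapsto h_{\theta,\nu}(y)$ belongs to the separable space $C([-2K,2K]\times\cV)$. We can therefore partition $\cY$ into countably many measurable cells, within each of which these maps differ by at most $\varepsilon\rho/(2K^D)$. Let $\cY_0$ be the union of all but finitely many cells. By Dini's theorem, (i) holds if enough cells are retained. Choose a point $y_c$ in each retained cell $c$.

Consider the Banach space of continuous functions $u$ with $u/w\to0$ at infinity, normed by $\sup|u|/w$. For fixed $\nu$, the functions $\bar\psi$ with $\psi$ bounded form a dense subspace. Indeed, a continuous linear functional has the form $u\mapsto\int(u/w)\,d\mu$ for a finite signed measure $\mu$. If it annihilates every $\bar\psi$, Assumption~\ref{as:mix} gives $\mu/w=0$. Density follows from the Hahn--Banach theorem.

For each $\nu$ we can thus choose bounded $\psi_{c,d}$ such that
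\[
\max_{c,\,d\le D}\ \sup_\theta\ \frac{|\varepsilon\bar\psi_{c,d}(\theta)-\chi(\theta)^dh_{\theta,\nu}(y_c)|}{w(\theta)}<\frac{\varepsilon\rho}2 .
\]
The numerators are uniformly bounded and jointly continuous, and $w\to\infty$. So the inequality persists, with the same $\psi_{c,d}$, on a neighborhood of $\nu$. Take a finite subcover, and let $a_{l,d}(\tilde y,y)$ be the function $\psi_{c,d}(y)$ attached to $O_l$ when $\tilde y$ lies in cell $c$. Since $h_{\theta,\nu}\ge\varepsilon$, $|\chi|\le K$ and $w\ge1$, the error in (ii) is at most $\varepsilon^{-1}(\varepsilon\rho w/2+\varepsilon\rho/2)\le\rho w$.
\end{proof}

\begin{lemma}\label{lem:fourier}
Let $|\omega|\le\omega_0$ and $g(b)=\E_\omega e^{\ii\omega b}$, with $\omega$ symmetric. Suppose that $s=(e^{\omega_0}+K+2)\omega_0^2\rho\le1$. Let $D$ be so large that the degree-$D$ Taylor polynomial of $e^{\ii tv}$ has error at most $\rho t^2$ for $|t|\le\omega_0$ and $|v|\le K$. Use the functions of Lemma~\ref{lem:inverse} in \eqref{eq:T}. On a regular design, for all $(\bbeta,\nu)\in\Omega$ and all $\ty$,
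\begin{equation}\label{eq:var}
\Var(T_l(k)\mid\ty)\le Cp,
\end{equation}
where $C$ depends only on $\omega_0$, $D$ and the bound on the $a_{l,d}$. If also $\nu\in O_l$ and $Z\le(M+2)n/K^4$, then
\begin{equation}\label{eq:bias}
\Big|\E[T_l(k)\mid\ty]-\sum_{j\in\cS_k}g(\beta_j)\Big|\le n\Big\{es(1+\sqrt M)+\frac{\omega_0\sqrt{2M+1}}K+\omega_0\rho(1+\sqrt M)^{1/2}\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
Regularity gives $\bbeta=\bA\btheta$ and $\|\bA\|\le1$. In particular, all rows and columns of $\bA$ have norm at most one. It suffices to prove the bounds for each fixed $\omega$, with $e^{\ii\omega\beta_j}$ in place of $g(\beta_j)$. We drop the index $l$ and write $P_j=\prod_iu_i(\omega A_{ji})$.

\emph{Variance.} For $|t|\le\omega_0$ we have $u_i(t)=1+\ii tb_i+O(t^2)$, where $b_i=\xi_ia_1(\tilde y_i,y_i)$ is real and bounded. Thus $|u_i(t)|\le1+Ct^2$, and every partial product in $P_j$ is bounded by a constant. Omitting the $i$th factor therefore changes $P_j$ by $O(|A_{ji}|)$. If $(\xi_i,y_i)$ is redrawn, so that $b_i$ becomes $b_i'$, then $P_j$ changes by
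\[
\ii\omega(b_i'-b_i)A_{ji}P_j+O(A_{ji}^2).
\]
The resulting change $\Delta_i$ of $\sum_{j\in\cS_k}P_j$ satisfies
\[
\sum_i|\Delta_i|^2\le C\sum_i\Big|\sum_{j\in\cS_k}A_{ji}P_j\Big|^2+C\sum_i\Big(\sum_jA_{ji}^2\Big)^2\le C\sum_j|P_j|^2+Cp\le C'p .
\]
The Efron--Stein inequality gives \eqref{eq:var}.

\emph{Bias.} Put $v_i=\chi(\theta_i)\I(\tilde y_i\notin\cY_0)$ and $w_i=w(\theta_i)$. By \eqref{eq:cond} and Lemma~\ref{lem:inverse},
\[
\E[\xi_ia_d(\tilde y_i,y_i)\mid\ty]=v_i^d+r_{i,d},\qquad|r_{i,d}|\le\rho w_i .
\]
Write $r_i=r_{i,1}$. The choice of $D$ gives
\[
\big|\E[u_i(t)\mid\ty]-e^{\ii tv_i}-\ii tr_i\big|\le(1+e^{\omega_0})\rho w_it^2 .
\]
Moreover, $|e^{\ii t(v_i+r_i)}-e^{\ii tv_i}-\ii tr_i|\le t^2(K|r_i|+r_i^2/2)$. Together these yield
\[
\big|\E[u_i(\omega A_{ji})\mid\ty]-e^{\ii\omega A_{ji}(v_i+r_i)}\big|\le sA_{ji}^2w_i^2 .
\]
The factors of $P_j$ are conditionally independent, and the exponentials have modulus one. Hence
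\begin{align*}
\big|\E[P_j\mid\ty]-e^{\ii\omega[\bA(\mathbf v+\mathbf r)]_j}\big|
&\le\exp\Big(s\sum_iA_{ji}^2w_i^2\Big)-1\\
&\le s\sum_iA_{ji}^2(e^{w_i^2}-1)\le es\sum_iA_{ji}^2(1+\theta_i^2).
\end{align*}
The second inequality is convexity, using $s\sum_iA_{ji}^2\le1$. Summing over $j$ gives the first term of \eqref{eq:bias}.

It remains to bound
\[
\sum_j\big|e^{\ii\omega[\bA(\mathbf v+\mathbf r)]_j}-e^{\ii\omega\beta_j}\big|\le\omega_0\sqrt n\,(\|\mathbf v-\btheta\|+\|\mathbf r\|).
\]
Since $w_i^2\le1+\theta_i^2$, we have $\|\mathbf r\|^2\le\rho^2n(1+\sqrt M)$. By the Cauchy--Schwarz inequality,
\[
\|\mathbf v-\btheta\|^2\le\sum_{|\theta_i|>K}\theta_i^2+\sum_{\tilde y_i\in\cY_0}\theta_i^2\le\frac{Mn}{K^2}+\sqrt{ZMn}\le\frac{(2M+1)n}{K^2}.
\]
These give the remaining two terms.
\end{proof}

Fix a countable algebra $\{B_1,B_2,\dots\}$ that generates the $\sigma$-field of $\cY$.

\begin{lemma}\label{lem:nuis}
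Under Assumptions~\ref{as:cont} and~\ref{as:nuis}, for every $r>0$ there are $J_1$ and $\zeta>0$ with the following property. Consider two regular designs, possibly of different sizes, with parameters $(\bbeta,\nu)$ and $(\bbeta',\nu')$ in their parameter spaces. If the means of the statistics \eqref{eq:nuis} for $B,B'\in\{B_1,\dots,B_{J_1}\}$ all differ by at most $\zeta$, then $\operatorname{dist}(\nu,\nu')<r$. Each of these statistics has variance at most $C/n$ for an absolute constant $C$.
\end{lemma}

\begin{proof}
Suppose that the first claim fails for $J_1=t$ and $\zeta=1/t$, for every $t\ge1$. This gives two sequences of problems with $\operatorname{dist}(\nu_t,\nu_t')\ge r$. Let $(G_t,H_t,Q_t)$ be the profiles \eqref{eq:profile} of the first sequence. Their fourth moments are at most $M$, and $H_t(\R)=\operatorname{tr}(\bR)/n\ge\kappa$.

Along a subsequence, $\nu_t\to\nu$, the measures $G_t$ and $H_t$ converge weakly to $G$ and $H$, and $Q_t(f,f')$ converges for all $f,f'$ in a countable dense subset of $C_0(\R)$. We have $H\le G$ and $H(\R)\ge\kappa$. If $f$ is continuous with at most linear growth, the moment bound gives $\int f^2dG_t\to\int f^2dG$. Since $0\le Q_t(f,f)\le\int f^2dG_t$, approximation in $L^2(G)$ shows that $Q_t$ converges on all such functions. The limit extends to a form $Q$ on $L^2(G)$, and $(G,H,Q)$ is a profile.

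For bounded $\psi$, the functions $\bar\psi$ computed at $\nu_t$ converge boundedly and locally uniformly to the one computed at $\nu$. So the quantities \eqref{eq:m} converge to those of $(\nu,G,H,Q)$. Along a further subsequence, the same holds for the second sequence. The two limits agree on indicators of the sets $B_j$. By the monotone class theorem, applied in one argument at a time, they agree on all bounded functions. Assumption~\ref{as:nuis} gives $\nu=\nu'$, a contradiction.

The variance bound is immediate for the first two statistics. For the third, let $\mathbf b,\mathbf b'$ be the two vectors of indicators. Redrawing $y_i$ changes it by at most $n^{-1}\{|(\bR\mathbf b)_i|+|(\bR\mathbf b')_i|+2\}$. The squares of these bounds sum to at most $18/n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) By Chebyshev's inequality, conditionally on $\ty$ for \eqref{eq:T}, each statistic leaves its band under the true parameter with probability at most $\alpha_n/J$. So $(\bbeta,\nu)\in\cC$ with probability at least $1-\alpha_n$. On this event $V\le\overline V$, and the FDP is at most $q-\alpha_n$. Hence the FDR is at most $q$.

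(b) \emph{Step 1: choice of the statistics.} Choose $K_0\ge1$ with $\sqrt M/(\kappa K_0^2)\le\eta/8$, and then $m$ with $\cos^{2m}(\eta/K_0)\le\eta/8$. Let $\omega$ be $K_0^{-1}$ times a sum of $2m$ independent random signs. Then $g(b)=\cos^{2m}(b/K_0)$ and $\omega_0=2m/K_0$. On a regular design, every point of $\Omega$ has $\|\bbeta\|^2\le\|\btheta\|^2\le n\sqrt M$. So at most $\eta p/8$ coefficients exceed $K_0$ in absolute value, and
\begin{equation}\label{eq:g}
V(k)\le\sum_{j\in\cS_k}g(\beta_j)\le V_\eta(k)+\eta p/4 .
\end{equation}
Next choose $K$, and then $\rho$, so that $s\le1$ and the expression in braces in \eqref{eq:bias} is at most $\kappa\eta/16$. Choose $D$ as in Lemma~\ref{lem:fourier} and apply Lemma~\ref{lem:inverse}. By the Lebesgue number lemma, there is $r>0$ such that every subset of $\cV$ of diameter at most $r$ lies in some $O_l$. Take $J_1$ and $\zeta$ from Lemma~\ref{lem:nuis}. The total number $J$ of statistics is bounded independently of $n$.

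\emph{Step 2: the table.} The vector of statistics \eqref{eq:nuis} has entries in $[-2,2]$. Partition its range into finitely many cubes of side at most $\zeta/3$. For each cube, collect all $\nu$ for which some regular design and some $\bbeta$ with $(\bbeta,\nu)\in\Omega$ give a mean vector within $\zeta/3$ of the cube, in the maximum norm. By Lemma~\ref{lem:nuis}, this collection has diameter at most $r$. Assign to the cube an index $l$ such that $O_l$ contains the collection. Let $\hat l$ be the index of the cube containing the observed vector.

\emph{Step 3: consequences of membership in $\cC$.} Since $\alpha_n^{-1/2}=O(n^{1/4})$, the bands in Algorithm~\ref{alg} have half-width $O(n^{-1/4})$ for \eqref{eq:nuis}, and $O(n^{3/4})$ for $Z$ and \eqref{eq:T}. These bounds are uniform over regular designs, $\Omega$ and $\ty$. Choose $n_0$ so that, for $n\ge n_0$, the three half-widths are at most $\zeta/3$, $n/K^4$ and $\eta p/16$, respectively.

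Let $(\bbeta',\nu')$ be any member of $\cC$. The first band gives $\nu'\in O_{\hat l}$. By Lemma~\ref{lem:inverse}(i) and the moment bound, the mean of $Z$ under $(\bbeta',\nu')$ is at most $(M+1)n/K^4$. The second band therefore gives $Z\le(M+2)n/K^4$. Now \eqref{eq:bias} applies to $(\bbeta',\nu')$ with the fixed index $l$ equal to the observed value of $\hat l$. With the third band, it yields
\begin{equation}\label{eq:member}
\Big|T_{\hat l}(k)-\sum_{j\in\cS_k}g(\beta_j')\Big|\le\eta p/8\qquad\text{at every grid point }k .
\end{equation}

\emph{Step 4: conclusion.} Work on the event $(\bbeta,\nu)\in\cC$. For all $k$ we have $k-k^-\le\eta p/4$. Applying \eqref{eq:g} and \eqref{eq:member} to each member of $\cC$ gives
\[
V(k)\le\overline V(k)\le T_{\hat l}(k^-)+\eta p/8+\eta p/4\le\widehat V(k).
\]
Applying them to the true parameter gives
\[
\widehat V(k)\le V_\eta(k^-)+\eta p\,(1/4+1/8+1/2)\le V_\eta(k)+\eta p .\qedhere
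\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $n_0(j)$ correspond to $\varepsilon=\eta=1/j$, for $j\ge2$. At sample size $n$, use the largest $j\le n$ with $n_0(j)\le n$, or $j=2$ if there is none. This index tends to infinity. Validity follows from Theorem~\ref{thm:main}(a), and part (a) follows from \eqref{eq:sandwich} and \eqref{eq:noacc}.

Let $k$ be any data-dependent index with $V(k)\le q'k+o_{\pr}(p)$. For fixed $c>0$, part (a) shows that with probability tending to one, either $k<cp$ or $\overline V(k)\le(q-\alpha_n)k$. In the second case $\hat k\ge k$. Hence $(k-\hat k)_+=o_{\pr}(p)$. Taking $k=k^*$ gives the first claim of (b). Taking $k=\#\cA(\ty)$ and using stability gives (c).

Finally, if $\hat k<p$, then $\overline V(\hat k)\le(q-\alpha_n)\hat k$ and $\overline V(\hat k+1)>(q-\alpha_n)(\hat k+1)$. By (a), $V(\hat k)=q\hat k+o_{\pr}(p)$, which gives the second claim of (b).
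\end{proof}

\section{Proofs of Proposition~\ref{prop:glm} and Theorem~\ref{thm:cox}}

Assumption~\ref{as:cont} is immediate from the densities in all three examples. Put $\se_s(\theta)=\exp(-se^\theta)$ for $s>0$. By uniqueness of Laplace transforms, a finite signed measure that annihilates $\se_s$ for all $s\in(0,1)$ is zero. In particular, these functions span a dense subspace of $L^2(\mu)$ for every finite measure $\mu$.

The definitions \eqref{eq:m} make sense for any Markov kernel in place of $F_{\theta,\nu}$. We regard $m_0$ and $m_1$ as measures, with $m_1\le m_0$.

\begin{lemma}\label{lem:W}
Consider two kernels into the same space, each paired with a profile. Suppose that their $m_0,m_1,m_2$ agree on a class of bounded functions whose span is dense in $L^2(\mu)$ for every finite measure $\mu$. Then they have the same measures $m_0$ and $m_1$, the same mass $H(\R)$, and the same bilinear form
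\[
W(\psi,\psi')=Q(\bar\psi,\bar\psi')+\int\Cov_\theta(\psi,\psi')\,H(d\theta),\qquad\psi,\psi'\in L^2(m_0).
\]
\end{lemma}

\begin{proof}
Taking $\mu$ to be the sum of the two versions of $m_0$ shows that both $m_0$ and $m_1$ agree. The total mass of $m_1$ is $H(\R)$. The map $\psi\mapsto\bar\psi$ is a contraction from $L^2(m_0)$ to $L^2(G)$. So $m_2$ is continuous on $L^2(m_0)$ and agrees there. Finally, $W(\psi,\psi')=m_2(\psi,\psi')+m_1(\psi\psi')$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:glm}]
In Example~\ref{ex:lin}, Assumption~\ref{as:mix} follows by taking Fourier transforms. The identity function $\psi(y)=y$ lies in $L^2(m_0)$, and $\bar\psi$ is affine. Thus $W(\psi,\psi)=H(\R)\Var\zeta_\nu$, and Lemma~\ref{lem:W} gives Assumption~\ref{as:nuis}.

In the Poisson model, $\psi_s(y)=(1-s)^y$ has $\bar\psi_s=\se_s$ for $s\in(0,1)$. This proves Assumption~\ref{as:mix}, and there is no nuisance parameter.

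A negative binomial response is Poisson with mean $e^U$, where $U=\theta+\zeta_\nu$ and $e^{\zeta_\nu}$ is gamma distributed with shape $\nu$ and mean one. Hence $\bar\psi_s(\theta)=\E_\theta\se_s(U)$. The characteristic function of $\zeta_\nu$ is a nonzero multiple of $\Gamma(\nu+\ii t)$ at each $t$, so it has no zeros. Assumption~\ref{as:mix} follows. If two values of $\nu$ give the same $m_0,m_1,m_2$, then Lemma~\ref{lem:W} applies to the two kernels of $U$, with the class $\{\se_s:0<s<1\}$. As above, the two variances of $\zeta_\nu$ agree. This variance is the trigamma function of $\nu$, which is strictly decreasing.
\end{proof}

The next identity is an instance of the covariance representation for infinitely divisible laws \citep{HPS98}. We include a direct proof. Let $E$ be standard exponential, and put
\[
\varrho(x)=\frac1{e^x-1},\qquad\sigma^2=\Var(\log E).
\]

\begin{lemma}\label{lem:gumbel}
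Let $U=\log E-\theta$, and let $\varphi$ be continuous and increasing with $\E\varphi(U)^2<\infty$. Then
\[
\Cov(U,\varphi(U))=\int_0^\infty\E[\varphi(U)-\varphi(U-x)]\,\varrho(x)\,dx .
\]
In particular, $\int_0^\infty x\varrho(x)\,dx=\sigma^2$.
\end{lemma}

\begin{proof}
By translation we may take $\theta=0$. By Fubini's theorem applied to the measure $d\varphi$, it suffices to prove the formula for the step functions $u\mapsto\I(u>\log s)$. Multiply both sides by $e^s$. By the memoryless property, the left side becomes $\E\log(s+E)-\E\log E$. With $v=e^x-1$, the right side becomes
\[
\int_0^\infty\frac{1-e^{-sv}}{v(1+v)}\,dv .
\]
Both expressions vanish as $s\downarrow0$, and both have derivative $\E(s+E)^{-1}$ in $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cox}]
Let $\Lambda_C(t)=\int_0^t\lambda_C$. For $t<\tau$,
\begin{equation}\label{eq:surv}
F_{\theta,\nu}(Y>t)=e^{-\Lambda_C(t)}\,\se_{\Lambda(t)}(\theta).
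\end{equation}
Since $\Lambda(t)$ takes every value in $(0,1)$, Assumption~\ref{as:mix} holds. To prove Assumption~\ref{as:nuis}, suppose that $(\nu,G,H,Q)$ and $(\nu',G',H',Q')$ give the same $m_0,m_1,m_2$.

\emph{Step 1: the censoring hazard.} Under $m_0$, censored observations have density $\lambda_C(t)\,m_0(Y>t)$ on $(0,\tau)$, and $m_0(Y>t)>0$. Hence $\lambda_C=\lambda_C'$.

\emph{Step 2: continuation beyond the end of follow-up.} Define
\[
\cL_0(s)=\int\se_s\,dG,\qquad\cL_1(s)=\int\se_s\,dH,\qquad\cL_2(s,s')=Q(\se_s,\se_{s'})-\cL_1(s+s'),
\]
and define primed versions likewise. The map $s\mapsto\se_s$ is real-analytic from $(0,\infty)$ to the bounded functions, because $x^je^{-sx}\le j!/s^j$ for $x\ge0$. So these functions are analytic in each argument. Both $\cL_0$ and $\cL_0'$ map $(0,\infty)$ onto $(0,1)$ with strictly negative slope. (Primes refer to the second model, not to derivatives.) Hence $\Phi=(\cL_0')^{-1}\circ\cL_0$ is an increasing analytic bijection of $(0,\infty)$. Put $\Phi(0)=0$.

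By \eqref{eq:surv} and Step~1, equality of $m_0$ gives $\Lambda'=\Phi\circ\Lambda$. Equality of $m_1$ and $m_2$ gives
\begin{equation}\label{eq:cont}
\cL_1(s)=\cL_1'(\Phi(s)),\qquad\cL_2(s,s')=\cL_2'(\Phi(s),\Phi(s'))
\end{equation}
for $s,s'\in(0,1)$. By the identity theorem, applied in one variable at a time, \eqref{eq:cont} holds for all $s,s'>0$.

\emph{Step 3: two uncensored models.} Put $\varphi(u)=\log\Phi(e^u)$, an increasing bijection of $\R$. Define two kernels for a real variable $U$:
\[
\text{model 1: }\ U=\log E-\theta,\qquad\qquad\text{model 2: }\ \varphi(U)=\log E-\theta .
\]
Pair them with $(G,H,Q)$ and $(G',H',Q')$, respectively. The conditional mean of $\I(U>\log s)$ is $\se_s$ in model 1 and $\se_{\Phi(s)}$ in model 2. By Step~2, Lemma~\ref{lem:W} applies with this class of indicators. From now on, $m_0$, $m_1$ and $W$ denote the common objects for $U$.

Model 1 shows that $U\in L^2(m_0)$, and model 2 shows that $\varphi(U)\in L^2(m_0)$. Let $\Delta=\varphi(U)-U$. For $u\in\R$, define
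\[
f_u(x)=\varphi(u)-\varphi(u-x),\qquad x\ge0 .
\]
This is an increasing bijection of $[0,\infty)$, with inverse $f_u^{-1}(x)=u-\varphi^{-1}(\varphi(u)-x)$.

In model 1, the conditional mean of $U$ is affine in $\theta$, so the term involving $Q$ vanishes in $W(U,\Delta)$. By Lemma~\ref{lem:gumbel},
\[
W(U,\Delta)=\iint f_u(x)\varrho(x)\,dx\,m_1(du)-\sigma^2H(\R).
\]
In model 2, the conditional mean of $\varphi(U)$ is affine. Applying Lemma~\ref{lem:gumbel} to $\varphi^{-1}$ gives
\[
W(\varphi(U),\Delta)=\sigma^2H(\R)-\iint f_u^{-1}(x)\varrho(x)\,dx\,m_1(du).
\]
Subtracting the first formula from the second,
\begin{equation}\label{eq:young}
W(\Delta,\Delta)=-\iint\{f_u(x)+f_u^{-1}(x)-2x\}\,\varrho(x)\,dx\,m_1(du).
\end{equation}

\emph{Step 4: the sign.} Young's inequality states that $\int_0^a(f_u+f_u^{-1})\ge a^2=\int_0^a2x\,dx$ for every $a>0$. The function $\varrho$ decreases to zero, so it is a nonnegative mixture of the indicators of intervals $(0,a)$. The inner integral in \eqref{eq:young} is therefore nonnegative, and $W(\Delta,\Delta)\le0$.

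On the other hand, $Q$ is positive semidefinite, so model 1 gives
\[
W(\Delta,\Delta)\ge\int\Var_\theta(\Delta)\,H(d\theta).
\]
Since $H\ne0$ and $U$ has an everywhere positive density, the continuous function $\varphi(u)-u$ must be constant. Thus $\Lambda'$ is a constant multiple of $\Lambda$. The normalization at $\tau$ gives $\Lambda'=\Lambda$, and hence $\nu'=\nu$.
\end{proof}

\section{Proof of Theorem~\ref{thm:binary}}

\begin{proof}[Proof of part (a)]
The $N$ responses attached to variable $j$ have law $P_\theta=F_\theta^{\otimes N}$ with $\theta=\beta_j$. We view $P_\theta$ as a vector in a finite-dimensional space. The vectors $\int P_\theta\,u(\theta)\,G_1(d\theta)$, with $u$ bounded, form a linear subspace. A linear functional that annihilates this subspace vanishes at $P_\theta$ for $G_1$-almost every $\theta$. By continuity it vanishes on the support of $G_1$, and in particular at $P_0$. Hence $P_0=\int P_\theta\,u\,dG_1$ for some bounded $u$, and comparing total masses gives $\int u\,dG_1=1$.

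Put $a=(1-\pi_0)/\|u\|_\infty$. The measure
\[
(\pi_0+a)\delta_0+(1-\pi_0-au)\,G_1
\]
is a probability law, and it induces the same distribution of the responses as the original prior. Under it, each posterior null probability is multiplied by $1+c$, where $c=a/\pi_0$. For any procedure, the prior-averaged FDR equals
\[
\E\Big[\frac{\sum_{j\in\widehat\cS}\pr(\beta_j=0\mid\by)}{\max(\#\widehat\cS,1)}\Big].
\]
It is therefore multiplied by exactly $1+c$. Both priors are supported on $\Omega$, so validity bounds the larger value by $q$.
\end{proof}

\begin{proof}[Proof of part (b)]
Let $\mathbf z$ be the unit vector proportional to $(1,2,4,\dots,2^{N-1})$. Complete it to an $N\times d$ matrix with orthonormal columns, and let $\bX$ be block diagonal with $b$ copies of this matrix. Write $P_{t,\gamma}$ for the law on $\{0,1\}^N$ of one block of responses when its coefficients are $(t,\gamma,\dots,\gamma)$. Put $a=M^{1/4}/4$. If $t\in[a,2a]$ and $0\le\gamma\le a/\sqrt d$ in each block, then the parameter lies in $\Omega$.

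We have
\[
P_{t,0}(\mathbf y)=\frac{e^{t\mathbf z^\top\mathbf y}}{\prod_i(1+e^{tz_i})},
\]
and the $2^N$ exponents $\mathbf z^\top\mathbf y$ are distinct. These functions of $t$ are thus linearly independent on $[a,2a]$. Consequently, the linear map $u\mapsto a^{-1}\int_a^{2a}P_{t,0}\,u(t)\,dt$ sends the bounded functions onto $\R^{2^N}$. It sends the ball $\|u\|_\infty\le1$ onto a neighborhood of the origin. By continuity in $\gamma$, there are $\gamma\in(0,a/\sqrt d\,]$ and $u$ with $\|u\|_\infty\le1$ such that
\[
\frac1a\int_a^{2a}P_{t,\gamma}\,dt=\frac1a\int_a^{2a}P_{t,0}\,\{1+u(t)\}\,dt .
\]
Comparing total masses shows that $(1+u)/a$ is a probability density on $[a,2a]$.

Drawing the blocks independently from the two sides of this identity gives two priors with the same distribution of $\by$. Under the first, every coefficient is at least $\gamma$. Under the second, only $b$ variables are non-null, so the FDP is at least $(\#\widehat\cS-b)/p$. Validity under the second prior gives $\E\#\widehat\cS\le b+qp$. The same bound holds on average under the first prior, and hence at some point of its support. Dividing by $p=db$ completes the proof.
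\end{proof}

\end{document}
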